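# Brownian Busemann functions and convergence to the directed landscape

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the directed landscape is the only directed metric with independent increments, fluctuations of KPZ size and short-range spatial dependence that preserves Brownian motion. For planar last-passage percolation with general i.i.d. weights, and for a wide class of lattice Hamilton–Jacobi equations, this reduces KPZ universality to a central limit theorem. In a direction of curvature where the Busemann functions have diffusive moments, the model converges to the directed landscape if and only if they satisfy Donsker's invariance principle. We verify all the hypotheses for an infinite-dimensional family of interacting diffusions whose only known solvable member is the O'Connell–Yor polymer. This gives unconditional convergence to the directed landscape, and in particular Tracy–Widom fluctuations, for the whole family.

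## 1. Introduction

### 1.1. Random growth and universality

Planar random growth is expected to look the same on large scales whatever the microscopic rule. After time $N$, heights should fluctuate on the scale $N^{1/3}$, decorrelate over distances $N^{2/3}$, and follow the Tracy–Widom laws. This is the Kardar–Parisi–Zhang (KPZ) universality conjecture.

The limit objects were found through exactly solvable models. The one-point law came first [2, 16], then the KPZ fixed point [18], and then the directed landscape [7, 8]. The landscape is a random directed metric that describes all initial conditions and all times together. Proofs of convergence have relied on an exact formula for the model, or on comparison with a model that has one.

### 1.2. Busemann functions

Busemann functions are available without solvability [12]. Janjigian, Rassoul-Agha and Seppäläinen [13] showed that they govern the semi-infinite geodesics of last-passage percolation with general weights. They also interpreted them as global solutions of a discrete stochastic Hamilton–Jacobi equation. The same authors have since proved that the shape function is differentiable [14] and that every nontrivial semi-infinite geodesic is generated by a Busemann function [15].

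For general weights this theory is qualitative. The distributional results of [13] concern exponential weights, for which the restriction of a Busemann function to a line is a random walk. We show that the large-scale form of this one property determines the entire scaling limit.

### 1.3. Results

1. A directed metric with independent increments, KPZ-size fluctuations and short-range dependence that preserves Brownian motion is the directed landscape (Theorem 3.1). No scale invariance and no exact formula are assumed.
2. Consider a lattice growth model with a curved growth rate whose Busemann functions have diffusive moments along one line. It converges to the directed landscape if and only if these functions satisfy Donsker's theorem (Theorem 4.1). The exponents $1/3$ and $2/3$ are part of the conclusion.
3. The diffusions $dh_i=F(h_{i-1}-h_i)\,dt+dW_i$ converge to the directed landscape for every $F$ in a large class of convex functions (Theorem 5.1). An example is $F(u)=e^u+e^{2u}$.

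The third result is unconditional and involves no small parameter. For last-passage percolation with general weights, the second result is a reduction. We do not verify its hypotheses for any new weight distribution.

### 1.4. Method and earlier work

The transition probabilities of the KPZ fixed point are Fredholm determinants, built from the weight of the Brownian paths that hit the initial profile [18]. We evolve the profile by the unknown metric. Brownian invariance makes the hitting kernel a martingale. A local change of the profile changes the kernel by an operator that is nearly of rank one, and a determinant is affine along rank-one perturbations. The determinant is therefore also a martingale, and this identifies the evolution.

Rank-one perturbations were used to verify Kolmogorov equations for TASEP and polynuclear growth in [19, 20], where the calculation is exact. Our linear identity is a relative of the identity of Rains [26] and Emrah, Janjigian and Seppäläinen [11]. Virág [27] proposed identifying the KPZ fixed point from Baik–Ben Arous–Péché statistics. To pass from the fixed point to the landscape we use the theorem of Dauvergne and Zhang [9].

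The closest universality results known to us are those of Quastel and Sarkar [25] and of [9], which treat exclusion processes by comparison with TASEP. For diffusions of the type considered here, Landon, Noack and Sosoe [17] proved the fluctuation exponents in equilibrium. Diehl, Gubinelli and Perkowski [10] obtained the KPZ equation under weak asymmetry. Our moment bounds combine the exit-point method of [3, 5] with the comparison of independent strips from [1, 6].

### 1.5. Organization of the paper

Section 2 defines the models. Sections 3–5 state the results and Section 6 lists open problems. Sections 7–9 contain the proofs. Appendix A states the results we quote, and Appendix B proves a monotonicity lemma.

### 1.6. Setting and notation

$W$ denotes a two-sided Brownian motion with $W(0)=0$ and $\operatorname{Var}W(x)=2|x|$, independent of the environment. The function $\delta_x$ equals $0$ at $x$ and $-\infty$ elsewhere. We write $\|\cdot\|_q$ for the $L^q$ norm, and
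$$\mathbb R^4_\uparrow=\{(x,s;y,t):s<t\},\qquad \langle b,f\rangle=\sup_x\{b(x)+f(x)\}.$$
A kernel $M(x,y)$ acts on functions from either side:
$$(bM)(y)=\sup_x\{b(x)+M(x,y)\},\qquad (Mf)(x)=\sup_y\{M(x,y)+f(y)\}.$$
Thus $\langle bM,f\rangle=\langle b,Mf\rangle$. For a function $\mathcal M$ on $\mathbb R^4_\uparrow$, put $\mathcal M_{s,t}(x,y)=\mathcal M(x,s;y,t)$. The directed landscape is denoted by $\mathcal L$. Constants $c,C$ may change from line to line.

## 2. Preliminaries on growth models

### 2.1. The dynamics

Fix $\kappa>0$. The *soft maximum* of a countable family is $\bigoplus_j a_j=\kappa^{-1}\log\sum_j e^{\kappa a_j}$.

Let $\omega=(\omega_{n,x})_{(n,x)\in\mathbb Z^2}$ be i.i.d. A *growth model* is a sequence of maps $\Theta_n$ of $[-\infty,\infty]^{\mathbb Z}$ into itself. The map $\Theta_n$ is a measurable function of $(\omega_{n,x})_{x\in\mathbb Z}$, covariant under shifts of $\mathbb Z^2$, with three properties.

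- **(M1)** $\Theta_n$ preserves order and commutes with the addition of constants.
- **(M2)** $\Theta_n\bigl(\bigoplus_j f_j\bigr)\le\bigoplus_j\Theta_nf_j$ for every countable family $(f_j)$.
- **(M3)** If $f=-\infty$ outside a finite interval $J$, then the restriction of $\Theta_nf$ to $J$ depends only on $f$ and $(\omega_{n,x})_{x\in J}$.

A *solution* is a function $h$ with $h(n,\cdot)=\Theta_nh(n-1,\cdot)$. The *passage times* are
$$G(m,x;n,y)=(\Theta_n\cdots\Theta_{m+1}\delta_x)(y),\qquad m\le n.$$
By (M1) and (M2), every solution satisfies
$$\sup_x\{h(m,x)+G(m,x;n,y)\}\ \le\ h(n,y)\ \le\ \bigoplus_x\{h(m,x)+G(m,x;n,y)\}.\tag{2.1}$$
In particular, $G$ satisfies the reverse triangle inequality.

The corner growth model is the case $\Theta_nf(y)=\omega_{n,y}+\max\{f(y),f(y-1)\}$. Replacing the maximum by a soft maximum gives the directed polymer.

### 2.2. Busemann functions

A *Busemann function of slope* $\lambda$ is a real-valued solution $B^\lambda$ on all of $\mathbb Z^2$, possibly defined on an extended probability space, with $B^\lambda(0,0)=0$ and the following properties. Its increments are jointly stationary with $\omega$. Its increments at time $n$ are independent of the noise at later times. Finally,
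$$\mathbb E B^\lambda(n,x)=\ell_\lambda(n,x):=\lambda x+\gamma(\lambda)n .$$
We call $\gamma$ the *growth rate*. The *characteristic velocity* is $c(\lambda)=-\gamma'(\lambda)$.

## 3. Brownian invariance and the directed landscape

Let $\mathcal M$ be a random continuous function on $\mathbb R^4_\uparrow$. Consider the following conditions. The numerical exponents are convenient values slightly below $1/3$ and $2/3$.

- **(L1) Composition.** Almost surely, for all $r<s<t$ and all $x,y$,
$$\mathcal M_{r,t}(x,y)=\sup_z\{\mathcal M_{r,s}(x,z)+\mathcal M_{s,t}(z,y)\}.$$
- **(L2) Increments.** The kernels of non-overlapping time intervals are independent. The law of $\mathcal M$ is invariant under shifts of space and time.
- **(L3) Size.** There is a random variable $\Xi$ with all moments finite such that, for all $u=(x,s;y,t)$,
$$\Bigl|\mathcal M(u)+\frac{(x-y)^2}{t-s}\Bigr|\le\Xi\,(t-s)^{0.32}(1+|u|)^{1/2}.$$
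- **(L4) Locality.** Restrict $\mathcal M_{0,\varepsilon}$ to the band $|x-y|\le\varepsilon^{0.65}$. Consider its two parts with $y\in[-\varepsilon^{-1},0]$ and with $y\in[\varepsilon^{0.6},\varepsilon^{-1}]$. For every $q$, their joint law is within total variation distance $O(\varepsilon^q)$ of the product of their laws as $\varepsilon\to0$.
- **(L5) Brownian invariance.** Let $t>0$. The function $W\mathcal M_{0,t}$ has the same increments in law as $W$. If $W_a(x)=W(x)+2ax$, then $\mathbb E(W_a\mathcal M_{0,t})(0)=a^2t$ for every $a\in\mathbb R$.

**Theorem 3.1.** *If $\mathcal M$ satisfies* (L1)–(L5), *then $\mathcal M$ has the law of the directed landscape.*

The landscape does satisfy these conditions. This follows from the theorem and Proposition 8.5, applied to any of the models of Section 5.

## 4. A criterion for KPZ universality

### 4.1. General growth models

Fix a growth model and a slope $\lambda_0$. We make two assumptions.

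- **(H1) Curvature.** A Busemann function $B^\lambda$ exists for each $\lambda$ in an open interval $I\ni\lambda_0$. The growth rate is $C^2$ on $I$, and $\gamma''(\lambda_0)>0$.
- **(H2) Moments.** For each $q$, uniformly over $\lambda\in I$ and over $y/n$ in a neighborhood of $c_0=c(\lambda_0)$,
$$\|B^\lambda(0,x)-\lambda x\|_q\le C_q|x|^{1/2},\qquad\|B^\lambda(1,0)\|_q\le C_q,\qquad\|G(0,0;n,y)\wedge0\|_q\le C_qn .$$

Given $v>0$, define
$$\mathsf h=\bigl(v^2\gamma''(\lambda_0)/2\bigr)^{1/3},\qquad\mathsf x=2\mathsf h^2/v,\qquad p_N(x,t)=\bigl(\lfloor Nt\rfloor,\lfloor c_0Nt+\mathsf xN^{2/3}x\rfloor\bigr).$$
With $p=p_N(x,s)$ and $p'=p_N(y,t)$, the rescaled passage times and solutions are
$$\mathcal M_N(x,s;y,t)=\frac{G(p;p')-\ell_{\lambda_0}(p'-p)}{\mathsf hN^{1/3}},\qquad[h]_N(y,t)=\frac{h(p')-\ell_{\lambda_0}(p')}{\mathsf hN^{1/3}}.$$
Convergence of random functions means convergence in law, uniformly on compact sets.

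**Theorem 4.1.** *Assume* (H1) *and* (H2), *and let $v>0$. The following are equivalent.*

(i) *For each $a\in\mathbb R$, with $\lambda=\lambda_0+aL^{-1/2}$, the process*
$$x\mapsto L^{-1/2}\bigl(B^\lambda(0,\lfloor Lx\rfloor)-\lambda Lx\bigr)$$
*converges as $L\to\infty$ to a two-sided Brownian motion of variance $v$.*

(ii) *$\mathcal M_N$ converges to the directed landscape $\mathcal L$.*

*Suppose these statements hold. Let $h_N$ be solutions whose data at time $0$ are independent of the later noise. Assume that $f_N=[h_N]_N(\cdot,0)$ converges to a continuous function $f$, and that $\sup_xf_N(x)/(1+|x|)$ is tight. Then, jointly with* (ii), *$[h_N]_N(y,t)$ converges on $\{t>0\}$ to the KPZ fixed point $(f\mathcal L_{0,t})(y)$.*

### 4.2. The corner growth model

Let $g(\xi)$ be the shape function of last-passage percolation in direction $(\xi,1-\xi)$. Let $\mathsf B^\xi(\cdot,\cdot)$ be the Busemann process of [13]. Identify $(n,y)$ with the site $-ye_1-(n-y)e_2$. Where $g$ is differentiable, $\mathsf B^\xi(\cdot,0)$ is then a Busemann function in the sense of Section 2.2, of slope $g'(\xi)$.

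**Corollary 4.2.** *Let the weights be i.i.d. and nonconstant, with all moments finite. Suppose that $g$ is $C^2$ near $\xi_0\in(0,1)$ and that $g''(\xi_0)<0$. Suppose also that for each $q$, uniformly in $\xi$ near $\xi_0$,*
$$\bigl\|\mathsf B^\xi(0,k(e_1-e_2))-kg'(\xi)\bigr\|_q\le C_q|k|^{1/2}.$$
*Then statements* (i) *and* (ii) *of Theorem 4.1 are equivalent at $\lambda_0=g'(\xi_0)$. When they hold, the rescaled Busemann functions for any finite set of values of $a$ converge jointly to the stationary horizon.*

## 5. Universality for interacting diffusions

Let $(W_i)_{i\in\mathbb Z}$ be independent standard Brownian motions. Consider the semi-discrete stochastic Hamilton–Jacobi equation
$$dh_i=F(h_{i-1}-h_i)\,dt+dW_i,\qquad i\in\mathbb Z.\tag{5.1}$$
Assume that $F\in C^2(\mathbb R)$ and that, for some $\kappa,C>0$,
$$F(-\infty)=0,\qquad0<\kappa F'\le F'',\qquad F'\le C(1+F).\tag{5.2}$$
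Every finite sum $\sum_ja_je^{\kappa_ju}$ with $a_j,\kappa_j>0$ qualifies. A single exponential gives the O'Connell–Yor polymer [22]. Solutions from general initial data, including $\delta_0$, are constructed in Section 9.

Let $V'=F$. For $\theta>0$, put $\psi(\theta)=\log\int e^{\theta u-V(u)}\,du$.

**Theorem 5.1.** *Assume* (5.2) *and fix $\theta>0$. Then $\psi'''(\theta)<0$. The time-one maps of* (5.1) *form a growth model that satisfies* (H1), (H2) *and statement* (i) *of Theorem 4.1, with*
$$\lambda_0=-\psi'(\theta),\qquad\gamma(\lambda_0)=\theta,\qquad c_0=1/\psi''(\theta),\qquad v=\psi''(\theta).$$
*Consequently the model converges to the directed landscape. In particular, the solution with initial data $\delta_0$ satisfies*
$$\frac{h_{\lfloor N/\psi''(\theta)\rfloor}(N)-N\bigl(\theta-\psi'(\theta)/\psi''(\theta)\bigr)}{\bigl(N|\psi'''(\theta)|/(2\psi''(\theta))\bigr)^{1/3}}\ \Longrightarrow\ \mathrm{TW}_{\mathrm{GUE}}.$$

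By the last part of Theorem 4.1, linear initial data give the flat KPZ fixed point, which has GOE Tracy–Widom fluctuations. Stationary initial data give the Baik–Rains law.

## 6. Open problems

1. Prove the hypotheses of Corollary 4.2, and statement (i), for general i.i.d. weights.
2. Does the curvature condition in (H1) follow from the other assumptions?
3. Extend Theorem 4.1 to attractive particle systems, such as zero-range processes, where (M2) does not hold pathwise.
4. Can (L4) be removed from Theorem 3.1?

## 7. Brownian invariance: proofs

Throughout this section $\mathcal M$ satisfies (L1)–(L5), and $\Lambda(\alpha,\beta)=(\alpha^3+\beta^3)/3$.

### 7.1. The hitting kernel

A *profile* is an upper semicontinuous function $f:\mathbb R\to[-\infty,\infty)$ whose support $\{f>-\infty\}$ is bounded and nonempty. Suppose $f$ is supported in $[-A,A]$, and let $Z=\langle W,f\rangle$. For complex $\alpha,\beta$ define
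$$k_f(\alpha,\beta)=e^{-A(\alpha^2+\beta^2)}\,E\exp\bigl\{\alpha(Z-W(-A))+\beta(Z-W(A))\bigr\},\qquad K_f=\frac{k_f}{\alpha+\beta}.\tag{7.1}$$
Here $E$ averages over $W$ only. Since $W$ has independent increments, $k_f$ does not depend on $A$.

Let $\mathbf Q$ be the measure on paths $X=z-W$ obtained by giving $z$ Lebesgue measure. Say that $X$ *hits* $f$ if $X(x)<f(x)$ for some $x$, that is, if $z<Z$. Integrating over $z$ gives, for $\Re\alpha,\Re\beta>0$,
$$K_f(\alpha,\beta)=e^{-A(\alpha^2+\beta^2)}\int\mathbf 1\{X\text{ hits }f\}\,e^{\alpha X(-A)+\beta X(A)}\,d\mathbf Q.\tag{7.2}$$
The *weight* of a set of paths is the same expression with the indicator of that set.

Let $\mathcal P(M,t)$ be the set of profiles with $f(x)\le M-x^2/(2t)$ for all $x$. Let $\Gamma$ be the contour $\{1+re^{\pm i\pi/3}:r\ge0\}$, oriented upward.

**Lemma 7.1.** *The following hold uniformly in $f\in\mathcal P(M,t)$.*

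(a) *On compact subsets of $\{\Re\alpha,\Re\beta>0\}$, the function $K_f$ is bounded. Restricting $f$ to $[-A,A]$, for an integer $A$, changes it there by at most $Ce^{-cA^2}$.*

(b) *There is an absolute constant $C_1$ such that, for $\alpha,\beta\in\Gamma$,*
$$|K_f(\alpha,\beta)|\le C\exp\bigl\{C(|\alpha|^2+|\beta|^2)+C_1t(|\alpha|^3+|\beta|^3)\bigr\}.$$

*Proof.* Put $R=|\alpha|+|\beta|$ and $r=\Re(\alpha+\beta)$. Split (7.2) according to the least integer $m\ge1$ such that $X$ hits $f$ within $[-m,m]$. The $m$th term may be computed with $A=m$. Its paths satisfy
$$z<\max_{[-m,m]}W+M-(m-1)^2/(2t).$$
The Gaussian bound on the oscillation of $W$ shows that this term has modulus at most
$$Cr^{-1}\exp\bigl\{CmR^2+rM-r(m-1)^2/(2t)\bigr\},$$
with $C$ absolute. Summing over $m$ gives (a). On $\Gamma$ we have $r\ge R/2\ge1$, and completing the square in $m$ gives (b). ∎

### 7.2. One time step

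For small $\varepsilon>0$ set
$$\eta=\varepsilon^{0.65},\qquad\ell=\varepsilon^{0.6},\qquad\rho=2\varepsilon^{0.3},\qquad w=\varepsilon^{0.29},\qquad A=\lceil(\log\varepsilon^{-1})^{2/3}\rceil.$$
A quantity is *negligible* if it is $O(\varepsilon^q)$ for every $q$. Both $e^{-cA^2}$ and the product of $e^{CA}$ with a negligible quantity are negligible.

Define the truncated kernel
$$\widehat{\mathcal M}(x,y)=\begin{cases}(\mathcal M_{0,\varepsilon}(x,y)\wedge\rho)\vee(-\rho),&|x-y|\le\eta,\\-\infty,&\text{otherwise.}\end{cases}$$
Suppose $\Xi\le\varepsilon^{-0.01}$. By (L3), the cutoff at $\pm\rho$ is then inactive for $|y|\le A+2$. Outside the band, $(x-y)^2/\varepsilon\ge\varepsilon^{0.3}$ dominates the error in (L3). Except with negligible probability, it also dominates $|W_a(x)-W_a(y)|$. Hence, uniformly for bounded $a$,
$$W_a\widehat{\mathcal M}=W_a\mathcal M_{0,\varepsilon}\ \text{ on }[-A-2,A+2],\ \text{ except with negligible probability.}\tag{7.3}$$

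In the next two lemmas, $f\in\mathcal P(M,t)$ is deterministic and supported in $[-A,A]$. All estimates are uniform in $f$. For small $\varepsilon$ we have $\widehat{\mathcal M}f\in\mathcal P(M+1,t)$.

**Lemma 7.2.** *For fixed $\alpha,\beta>0$, the difference $\mathbb EK_{\widehat{\mathcal M}f}(\alpha,\beta)-e^{\varepsilon\Lambda(\alpha,\beta)}K_f(\alpha,\beta)$ is negligible.*

*Proof.* Write $\approx$ for equality up to a negligible error. Let $\widehat W=W\widehat{\mathcal M}$ and $\widehat Z=\langle\widehat W,f\rangle=\langle W,\widehat{\mathcal M}f\rangle$. Define
$$Y=\alpha\bigl(\widehat Z-W(-A-1)\bigr)+\beta\bigl(\widehat Z-W(A+1)\bigr),$$
$$Y_-=\alpha\bigl(W(-A-1)-\widehat W(-A-2)\bigr),\qquad Y_+=\beta\bigl(W(A+1)-\widehat W(A+2)\bigr).$$
For every value of $\widehat{\mathcal M}$, each fixed moment of $e^Y$ and of $e^{Y_\pm}$ is $e^{O(A)}$.

The sum $Y+Y_-+Y_+$ is the exponent in (7.1), with $\widehat W$ and $A+2$ in place of $W$ and $A$. By (7.3) and (L5),
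$$\mathbb Ee^{Y+Y_-+Y_+}\approx e^{(A+2)(\alpha^2+\beta^2)}k_f(\alpha,\beta).$$
The three variables use increments of $W$ over non-overlapping intervals. They use $\widehat{\mathcal M}(\cdot,y)$ for $|y|\le A$, for $y=-A-2$ and for $y=A+2$, respectively. By (L4), the expectation factorizes up to a negligible error.

Put $c_-(\alpha)=e^{-\alpha^2}\mathbb Ee^{Y_-}$ and $c_+(\beta)=e^{-\beta^2}\mathbb Ee^{Y_+}$. We have shown that
$$c_-(\alpha)\,c_+(\beta)\,\mathbb Ek_{\widehat{\mathcal M}f}(\alpha,\beta)\approx k_f(\alpha,\beta).\tag{7.4}$$
The entire functions $c_\pm$ do not depend on $f$. They equal $1$ at the origin and tend to $1$ locally uniformly as $\varepsilon\to0$.

To identify them, take $f=\delta_0$, for which $k_f=1$. For this $f$, the proof of (7.4) works uniformly for complex $\alpha,\beta$ in a compact set. By Cauchy's formula we may therefore differentiate (7.4).

Let $\varphi=\mathbb Ek_{\widehat{\mathcal M}\delta_0}$. For real $\beta$ and $\alpha=-\beta$, the integrand in (7.1) is the Cameron–Martin density that gives $W$ the drift $-2\beta$. Hence $\varphi(-\beta,\beta)=1$, and
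$$\partial_2\varphi(-\beta,\beta)=\mathbb E(W_{-\beta}\widehat{\mathcal M})(0)\approx\varepsilon\beta^2.$$
The last step uses (7.3), (L5), and the moment bounds supplied by (L3).

It follows that $(\log c_+)'(\beta)\approx-\varepsilon\beta^2$ and $c_-(-\beta)c_+(\beta)\approx1$. Thus $c_-(\alpha)c_+(\beta)\approx e^{-\varepsilon\Lambda(\alpha,\beta)}$. Substitute this into (7.4). ∎

Now fix positive numbers $\alpha_1,\dots,\alpha_k,\beta_1,\dots,\beta_k$. Let $\mathsf K(f)$ be the matrix $[K_f(\alpha_a,\beta_b)]_{a,b\le k}$. For a matrix, $|\cdot|$ is the sum of the moduli of its entries.

**Lemma 7.3.** *There are martingale differences $d_j$ such that*
$$\mathsf K(\widehat{\mathcal M}f)-\mathbb E\mathsf K(\widehat{\mathcal M}f)=\sum_jd_j .$$
*Each $d_j$ is the sum of a matrix of rank at most one and an error $e_j$, and $\sum_j\mathbb E|e_j|^2\le Cw^4$.*

*Proof.* Cover $[-A,A]$ from left to right by consecutive closed intervals $I_1,I_2,\dots$ of length $\ell$. Put
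$$g_j(x)=\sup_{y\in I_j}\{\widehat{\mathcal M}(x,y)+f(y)\}.$$
Then $\widehat{\mathcal M}f=\max_jg_j\ge f-\rho$. Let $\mathbb E_j$ denote conditional expectation given $g_1,\dots,g_j$, and set $d_j=(\mathbb E_j-\mathbb E_{j-1})\mathsf K(\widehat{\mathcal M}f)$.

**Step 1: localization.** Let $D_j$ be the matrix of weights of the paths that hit $g_j\vee g_{j+1}$, but hit neither $f-\rho$ nor any other $g_i$. Then
$$\mathsf K(\widehat{\mathcal M}f)=\mathsf K\Bigl((f-\rho)\vee\max_{i\ne j,j+1}g_i\Bigr)+D_j .$$
The first term is a bounded function of $(g_i)_{i<j}$ and $(g_i)_{i\ge j+2}$. By (L4), the second of these families is independent of $(g_i)_{i\le j}$ up to a negligible error in total variation. Hence
$$d_j=(\mathbb E_j-\mathbb E_{j-1})D_j+\text{a term negligible in }L^2.\tag{7.5}$$

A path contributes to at most two of the $D_j$. So, entrywise,
$$\sum_jD_j\le2\bigl[\mathsf K(\widehat{\mathcal M}f)-\mathsf K(f-\rho)\bigr].$$
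Whatever the value of $\widehat{\mathcal M}$, we have $\langle W,\widehat{\mathcal M}f\rangle\le\langle W,f\rangle+w$ outside a set of paths $W$ of negligible probability. By (7.1) and Lemma 7.1(a), this gives the deterministic bound
$$\sum_j|D_j|\le Cw.\tag{7.6}$$

**Step 2: $D_j$ is nearly of rank one.** Let $m_j$ be the maximum of $f$ on $I_j\cup I_{j+1}$. We may assume it is finite, since otherwise $D_j=0$. Let $x_j=\min I_j-\ell$.

A path counted in $D_j$ goes below $m_j+\rho$ somewhere in $[x_j,x_j+4\ell]$. It is at least $m_j-\rho$ at a point of this interval where $f=m_j$. Paths that oscillate by more than $w/2$ on the interval have negligible weight, because $w^2/\ell=\varepsilon^{-0.02}$. All the remaining paths satisfy $|X(x_j)-m_j|\le w$.

The Markov property at $x_j$ now gives, up to a negligible error,
$$D_j(a,b)=\int_{m_j-w}^{m_j+w}L_a(z)R_b(z)\,dz .$$
Here $L_a(z)$ is the weight of the part of the path to the left of $x_j$, given $X(x_j)=z$. The factor $R_b(z)\ge0$ is the weight of the part to the right.

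To the left of $x_j$, the only constraint is to stay above $(f-\rho)\vee\max_{i<j}g_i$. So $L_a$ is a function of $g_1,\dots,g_{j-1}$. Lemma B.1 gives numbers $\vartheta_a$, depending only on $g_1,\dots,g_{j-1}$, such that $\vartheta_1=1$ and
$$|L_a(z)-\vartheta_aL_1(z)|\le CwL_a(z)\qquad\text{for }|z-m_j|\le w .$$
Therefore $D_j(a,b)=\vartheta_aU_b$ with $U_b=\int L_1R_b$, up to an error of at most $Cw|D_j|$ and a negligible term.

**Step 3: conclusion.** The numbers $\vartheta_a$ pass through both conditional expectations in (7.5). So $d_j$ equals the matrix $[\vartheta_a(\mathbb E_j-\mathbb E_{j-1})U_b]$, which has rank at most one, plus an error $e_j$. Up to a negligible term, $\mathbb E|e_j|^2\le Cw^2\,\mathbb E|D_j|^2$. Sum over $j$ and use (7.6). ∎

### 7.3. Determinants

Fix a profile $f$, a time $t>0$, and $M$ such that $f\in\mathcal P(M,t)$. Let $\varepsilon=t/n$, where $n$ is a power of $2$. Let $\widehat{\mathcal M}^{(i)}$ be the truncated kernel of the time interval $[t-(i+1)\varepsilon,\,t-i\varepsilon]$.

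Set $f_0=f$, and let $f_{i+1}$ be the restriction of $\widehat{\mathcal M}^{(i)}f_i$ to $[-A,A]$. Define the stopping time
$$\sigma=n\wedge\min\{i:f_i\notin\mathcal P(M,t)\}.$$
For small $\varepsilon$ we have $f_i\in\mathcal P(M+1,t)$ for all $i\le\sigma$.

**Proposition 7.4.** *For every $k$, and all $\alpha_a,\beta_b$ with positive real parts,*
$$\lim_{\varepsilon\to0}\mathbb E\det\bigl[e^{-\sigma\varepsilon\Lambda(\alpha_a,\beta_b)}K_{f_\sigma}(\alpha_a,\beta_b)\bigr]_{a,b\le k}=\det\bigl[K_f(\alpha_a,\beta_b)\bigr]_{a,b\le k}.$$

*Proof.* The expectations are analytic in the parameters. By Lemma 7.1(a) they are locally bounded, uniformly in $\varepsilon$. By Vitali's theorem it suffices to treat positive parameters.

Let $\mathsf M_i=[e^{-i\varepsilon\Lambda(\alpha_a,\beta_b)}K_{f_i}(\alpha_a,\beta_b)]$. The exponential factor multiplies rows and columns by constants, so it preserves rank. For $i<\sigma$, apply Lemmas 7.1(a), 7.2 and 7.3 conditionally on the earlier steps, using (L2). This expresses $\mathsf M_\sigma-\mathsf M_0$ as a sum of martingale differences $d$ and of terms whose total is negligible.

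Each $d$ is a matrix of rank at most one plus an error $e$. All partial sums are uniformly bounded. Hence
$$\sum\mathbb E|d|^2\le C,\qquad\sum\mathbb E|e|^2\le Cw^4/\varepsilon=C\varepsilon^{0.16}.$$

For bounded matrices $\mathsf M$ and $d$, expand $\det(\mathsf M+d)-\det\mathsf M$ in the minors of $d$. The term linear in $d$ has conditional mean zero. Every other term is a sum of bounded multiples of $2\times2$ minors of $d$. These minors are at most $C(|d|+|e|)|e|$, because $d-e$ has rank at most one. By the Cauchy–Schwarz inequality,
$$|\mathbb E\det\mathsf M_\sigma-\det\mathsf M_0|\le C\varepsilon^{0.08}.\qquad∎$$

### 7.4. Proof of Theorem 3.1

Fix $x_1<\dots<x_m$ and real numbers $r_1,\dots,r_m$. Define
$$u(\tau,f)=\mathbb P\bigl\{(\mathcal L_{0,\tau}f)(x_i)\le r_i\text{ for all }i\bigr\}.$$

**Step 1: a series for $u$.** Let $f$ be a profile. By Theorem A.2, (7.2) and Fubini's theorem, $u(\tau,f)=\det(I+Q-T)$. Here $Q$ is the strictly triangular heat-kernel part, and
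$$T=\frac1{(2\pi i)^2}\iint_{\Gamma^2}e^{\tau\Lambda(\alpha,\beta)}K_f(\alpha,\beta)\;\phi_\alpha\otimes\chi_\beta\;d\alpha\,d\beta,$$
with $\phi_\alpha(i,z)=e^{-x_i\alpha^2-z\alpha}$ and $\chi_\beta(j,z)=e^{x_j\beta^2-z\beta}$.

The operator $Q$ is bounded and nilpotent, so $u(\tau,f)=\det(I-(I+Q)^{-1}T)$. Let $J(\beta,\alpha)$ be the bilinear pairing of $\chi_\beta$ with $(I+Q)^{-1}\phi_\alpha$. Expanding the determinant and symmetrizing gives
$$u(\tau,f)=\sum_{k\ge0}\frac{(-1)^k}{(k!)^2}\int_{\Gamma^{2k}}\det\bigl[e^{\tau\Lambda(\alpha_a,\beta_b)}K_f(\alpha_a,\beta_b)\bigr]\det\bigl[J(\beta_a,\alpha_b)\bigr]\prod_{a=1}^k\frac{d\alpha_a\,d\beta_a}{(2\pi i)^2}.\tag{7.7}$$
The function $J$ depends on neither $\tau$ nor $f$. It satisfies $|J(\beta,\alpha)|\le Ce^{C(|\alpha|^2+|\beta|^2)}$ on $\Gamma^2$.

**Step 2: the stopped identity.** On $\Gamma$ we have $\Re\alpha^3\le C-|\alpha|^3/2$. Suppose $t\le c_1\tau$, where $c_1$ is a small absolute constant. Lemma 7.1(b) then gives
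$$\bigl|e^{(\tau-\sigma\varepsilon)\Lambda}K_{f_\sigma}\bigr|\le Ce^{-c(|\alpha|^3+|\beta|^3)}\quad\text{on }\Gamma^2,$$
with constants that are deterministic and independent of $\varepsilon$.

By Hadamard's inequality, the $k$th term of (7.7) for $u(\tau-\sigma\varepsilon,f_\sigma)$ has a deterministic integrable majorant. Its integral is at most $C^kk^k/(k!)^2$, which is summable in $k$. Proposition 7.4 and dominated convergence give
$$\lim_{\varepsilon\to0}\mathbb E\,u(\tau-\sigma\varepsilon,f_\sigma)=u(\tau,f).\tag{7.8}$$

**Step 3: removing the truncations.** Almost surely, for small $\varepsilon$, the cutoff at $\pm\rho$ is inactive in every time step. Then $f_i\le\mathcal M_{t-i\varepsilon,t}f$ for all $i\ge1$. By (L3), all these functions lie below $M'-x^2/(2t)$ for a finite random $M'$. Thus $\limsup_{\varepsilon\to0}\mathbb P(\sigma<n)$ tends to $0$ as $M\to\infty$.

Let $x$ range over a compact set, and choose $y$ to maximize $\mathcal M_{0,t}(x,y)+f(y)$. Use (L1) to choose maximizing intermediate points successively at the dyadic times. By (L3), these points stay in a bounded random interval.

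Condition (L3) also shows that the point chosen in the middle of a time interval of length $\delta$ lies within $C\delta^{0.66}$ of the average of its two endpoints. Here $C$ is random. The steps at mesh $\varepsilon$ are therefore at most $C\varepsilon^{0.66}<\eta$.

It follows that, almost surely, $f_n=\mathcal M_{0,t}f$ on any given compact set once $\varepsilon$ is small. Let $\varepsilon\to0$ and then $M\to\infty$ in (7.8). Since $0\le u\le1$, we obtain
$$\mathbb E\,u(\tau-t,\mathcal M_{0,t}f)=u(\tau,f),\qquad t\le c_1\tau.\tag{7.9}$$

**Step 4: conclusion.** By monotone convergence, (7.9) extends to upper semicontinuous $f$ of unbounded support. Iterating it with (L1) and (L2) gives
$$\mathbb E\,u(\tau,\mathcal M_{0,t}f)=u(\tau+t,f)\qquad\text{for all }\tau,t>0 .$$
Let $f$ be a profile. Then $\mathcal M_{0,t}f$ is continuous and bounded above. For such a function $h$, the shape bound in Theorem A.1 gives $\mathcal L_{0,\tau}h\to h$ pointwise as $\tau\to0$. Therefore $\mathcal M_{0,t}f$ and $\mathcal L_{0,t}f$ have the same finite-dimensional distributions. Theorem A.3 completes the proof. ∎

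## 8. The criterion for universality: proofs

Assume (H1) and (H2). Shrink $I$ so that $\gamma''$ is bounded between positive constants. Define
$$\bar B^\lambda=B^\lambda-\ell_\lambda,\qquad\bar G^\lambda(p;p')=G(p;p')-\ell_\lambda(p'-p).$$
For $y/n\in c(I)$, put $g(n,y)=\min_{\lambda\in I}\ell_\lambda(n,y)$. The minimum is attained where $c(\lambda)=y/n$. The function $g(1,\cdot)$ is $C^2$, with second derivative $-1/\gamma''$. By (2.1),
$$G(p;p')\le B^\mu(p')-B^\mu(p)\qquad\text{for every }\mu\in I.\tag{8.1}$$

### 8.1. Exit estimates

Fix $\lambda$ and a large $n$. For a site $z=(r,x)$ with $0\le r\le n$, put $d(z)=n^{-1/3}|x-c(\lambda)r|$. For $L\ge1$, consider the strip $S=\{z:d(z)\le Ln^{1/3}\}$. Its *middle half* is the set where $d(z)\le Ln^{1/3}/2$.

Given a solution $h$, let $h^S$ be obtained from the same initial data by resetting the heights outside $S$ to $-\infty$ at every time. Induction with (M1) and (M2) gives, for $p'$ at time $n$,
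$$e^{\kappa h^S(p')}\le e^{\kappa h(p')}\le e^{\kappa h^S(p')}+\sum_{z\notin S}e^{\kappa[h(z)+G(z;p')]}.\tag{8.2}$$
By (M3), $h^S$ uses only noise within a bounded distance of $S$.

Let $E_L$ be the event that
$$|\bar B^\mu(z)|\le\tfrac1{20}\max\{Ln^{1/3},d(z)\}$$
for all $z$ at times in $[0,n]$ and all $\mu\in\{\lambda,\lambda\pm n^{-1/3}\}$.

**Lemma 8.1.** *There is a constant $L_0$ such that the following holds on $E_L$ for $L\ge L_0$. Let $p,p'$ lie in the middle half of $S$. Then each of the sums*
$$\sum_{z\notin S}e^{\kappa[\bar G^\lambda(p;z)+\bar G^\lambda(z;p')]}\qquad\text{and}\qquad\sum_{z\notin S}e^{\kappa[B^\lambda(z)+G(z;p')-B^\lambda(p')]},$$
*taken over the sites for which the passage times are defined, is at most $\frac12e^{-\kappa Ln^{1/3}/10}$.*

*Proof.* Let $z\notin S$. Choose the sign in $\mu=\lambda\pm n^{-1/3}$ according to the side of $S$ on which $z$ lies. Taylor expansion of $\gamma$ gives
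$$(\ell_\mu-\ell_\lambda)(p'-z)\le-d(z)/2+Cn^{1/3}.$$
By (8.1) and the definition of $E_L$, it follows that $\bar G^\lambda(z;p')\le-d(z)/3$. The opposite choice of sign gives $\bar G^\lambda(p;z)\le-d(z)/3$.

Each term of either sum is therefore at most $e^{-\kappa d(z)/5}$. These terms add up to at most $Cn^{4/3}e^{-\kappa Ln^{1/3}/5}$. ∎

### 8.2. The exponent one third

Put $J_n^\lambda=\bar B^\lambda(n,\lfloor c(\lambda)n\rfloor)$.

**Lemma 8.2.** *For every $q$, uniformly in large $n$ and in $\lambda$ near $\lambda_0$,*
$$\|J^\lambda_n\|_q\le C_qn^{1/3}\qquad\text{and}\qquad\mathbb P(E_L^c)\le C_qL^{-q}.$$

*Proof.* Fix $q\ge6$ and a small $\delta>0$. Let $I_m$ be the closed interval centered at $\lambda_0$ with radius $\min\{2\delta,\ \delta+5m^{-1/3}\}$. We prove by induction on $n$ that, for a large constant $K$,
$$\|J_n^\lambda\|_q\le Kn^{1/3}\qquad\text{for all }\lambda\in I_n.\tag{8.3}$$
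For bounded $n$ this follows from (H2). In the inductive step, constants do not depend on $K$.

**Step 1: the event $E_L$.** Let $n$ be large and $\lambda\in I_n$. The three slopes $\mu$ in the definition of $E_L$ lie in $I_{\lceil n/2\rceil}$.

Take two sites whose times differ by $m\le n$ and whose coordinates $x-c(\lambda)r$ differ by $x'$. Split the time interval into two halves, and note that $|c(\mu)-c(\lambda)|m\le Cm^{2/3}$. The induction hypothesis and (H2) then bound the $L^q$ norm of the increment of $\bar B^\mu$ by $CK(m^{1/3}+|x'|^{1/2})$.

Since $q>5$, Kolmogorov's chaining argument applies. It bounds the $L^q$ norm of the oscillation of $\bar B^\mu$ by $CKn^{1/3}$ on any parallelogram of duration $n$, width $n^{2/3}$ and velocity $c(\lambda)$. Cover the times $[0,n]$ by such parallelograms, and use (H2) for their corners at time $0$. A union bound gives
$$\mathbb P(E_L^c)\le CK^qL^{1-q}.\tag{8.4}$$

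**Step 2: independent strips.** Let $p'=(n,\lfloor c(\lambda)n\rfloor)$. Let $h$ be the solution with initial data $\lambda x$, and put $X=h^S(p')-\ell_\lambda(p')$. On $E_L$, Lemma 8.1 and (8.2) applied to $B^\lambda$ give
$$|J^\lambda_n-X|\le\kappa^{-1}\log2+\max_{|x|\le Ln^{2/3}}|\bar B^\lambda(0,x)|.$$
By (H2), this maximum is $O(L^{1/2}n^{1/3})$ in every $L^{q'}$.

Translate the construction in space by $\lceil3Ln^{2/3}\rceil$. The translate of $X$ is an independent copy of $X$. The translate of $J_n^\lambda$ differs from $J_n^\lambda$ by two spatial increments of $\bar B^\lambda$. These are also $O(L^{1/2}n^{1/3})$ in every $L^{q'}$.

This controls the difference of two independent copies of $X$, and hence that of two independent copies $J,J'$ of $J^\lambda_n$:
$$\mathbb P\bigl(|J-J'|>rn^{1/3}\bigr)\le CK^qL^{1-q}+C_{q'}(L^{1/2}/r)^{q'}.$$
Take $L=r^{3/2}$ and $q'=5q$. Since $q\ge6$, the right side is at most $CK^qr^{-5q/4}$ for large $r$. As $\mathbb EJ=0$,
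$$\|J\|_q\le\|J-J'\|_q\le CK^{4/5}n^{1/3}.$$
This proves (8.3) when $K$ is large. The second claim follows from (8.4), since $q$ is arbitrary. ∎

**Lemma 8.3.** *For every $q$, uniformly for $y/n$ near $c_0$,*
$$\|G(0,0;n,y)-g(n,y)\|_q\le C_qn^{1/3}.$$

*Proof.* Choose $\lambda$ with $c(\lambda)=y/n$. The bound on the positive part follows from (8.1) and Lemma 8.2.

For the negative part, let $\Delta(n,y)=\|(g(n,y)-G(0,0;n,y))^+\|_q$. Put $m=\lfloor n/2\rfloor$ and
$$Y=\max\bigl\{g(m,x)+G(m,x;n,y):|x-ym/n|\le n^{3/4}\bigr\}.$$
Apply Lemma 8.1 on the time interval $[m,n]$, with $L_0\le L\le n^{1/13}$. On the corresponding event $E_L$, (2.1) provides a point $(m,x)$ of the strip with
$$G(m,x;n,y)\ge B^\lambda(n,y)-B^\lambda(m,x)-C\log n .$$
At this point $g(m,x)\ge\ell_\lambda(m,x)-CL^2n^{1/3}$. Hence $Y\ge g(n,y)-CL^2n^{1/3}$ on $E_L$. Use Lemma 8.2 for these values of $L$, and the last bound of (H2) on the remaining event. We get $\|(g(n,y)-Y)^+\|_q\le Cn^{1/3}$.

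The maximizer in the definition of $Y$ is independent of the noise up to time $m$. The reverse triangle inequality therefore gives
$$\Delta(n,y)\le Cn^{1/3}+\max_{|x-ym/n|\le n^{3/4}}\Delta(m,x).$$
Each application changes the velocity by at most $3n^{-1/4}$. We may thus iterate until the time falls below a large constant, with all velocities remaining near $c_0$. The last term is bounded by (H2), and the errors form a geometric series. ∎

**Lemma 8.4.** *For $R\ge1$ there are random variables $\Xi_{N,R}$, with $\|\Xi_{N,R}\|_q\le C_qR^{1/4}$ for all $q$, that have the following property. For each $\delta>0$ and all $N\ge N_0(R,\delta)$,*
$$\Bigl|\mathcal M_N(x,s;y,t)+\frac{(x-y)^2}{t-s}\Bigr|\le\Xi_{N,R}\,(t-s)^{0.32}\qquad\text{on }[-R,R]^4\cap\{t-s\ge\delta\}.$$

*Proof.* Fix a large power of two, $m_0$. The $m_0$-grid is $\mathbb Z^2$. For a larger power of two $m$, the $m$-grid is $m\mathbb Z\times\lceil m^{2/3}\rceil\mathbb Z$.

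An *$m$-link* is a pair of points of the $m$-grid or the $2m$-grid with three properties. Their times differ by between $m$ and $16m$. Their velocity is in the range of Lemma 8.3. Their rescaled coordinates are at most $20R$ in modulus. There are at most $CR^3(1+N/m)^3$ such links.

Let $\Xi'$ be the maximum of
$$|G-g|\big/\bigl(N^{1/3}(m/N)^{0.32}\bigr)$$
over all $m$ and all $m$-links. Lemma 8.3 and a union bound with $q$ large give $\|\Xi'\|_q\le C_qR^{1/4}$.

Let $p,p'$ be the two lattice points in the statement. Join them by a chain of links whose scales double from $m_0$ toward the middle and then halve. At scale $m$, choose the grid points within $Cm^{2/3}$ of the straight segment from $p$ to $p'$.

Expand $g$ along each link about the velocity of $p'-p$. The linear terms add up to $g(p'-p)$, and an $m$-link has error $O(m^{1/3})$. The reverse triangle inequality gives
$$G(p;p')\ge g(p'-p)-C(1+\Xi')N^{1/3}(t-s)^{0.32}.$$

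For the upper bound, extend the segment at both ends to a link $(p_0,p_0')$ of comparable duration. Then
$$G(p;p')\le G(p_0;p_0')-G(p_0;p)-G(p';p_0'),$$
and the lower bound just proved applies to the last two terms.

Finally, $\mathsf x^2=2\mathsf h\gamma''(\lambda_0)$. Hence the rescaled value of $g(p'-p)$ converges to $-(x-y)^2/(t-s)$, uniformly on the given set. ∎

### 8.3. Subsequential limits

**Proposition 8.5.** *The sequence $\mathcal M_N$ is tight. Every subsequential limit $\mathcal M$ is continuous and satisfies* (L1)–(L4). *Along the subsequence, the solutions in Theorem 4.1 converge to $f\mathcal M_{0,t}$. If statement* (i) *of Theorem 4.1 holds, then $\mathcal M$ also satisfies* (L5).

*Proof.* **Step 1: composition.** Restrict attention to a compact subset of $\mathbb R^4_\uparrow$. Apply Lemma 8.1 with $\lambda=\lambda_0$, with $n$ a multiple of $N$, and with $L$ large. By Lemmas 8.2 and 8.4, with probability close to one, the sites outside $S$ contribute at most half of $e^{\kappa G(p;p')}$ to the upper bound (2.1). Thus, for $s<r<t$,
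$$\mathcal M_N(x,s;y,t)=\max_{|z|\le C}\{\mathcal M_N(x,s;z,r)+\mathcal M_N(z,r;y,t)\}+O(N^{-1/3}\log N).\tag{8.5}$$
Here and in Step 2, $C$ denotes a random constant that is tight in $N$.

**Step 2: tightness.** Take $r=t-\delta$ in (8.5). By Lemma 8.4, the maximizer satisfies $|z-y|\le C\delta^{1/2}$. Use the same $z$ for any endpoint $(y',t')$ within distance $\delta^2$ of $(y,t)$. This gives
$$\mathcal M_N(x,s;y',t')\ge\mathcal M_N(x,s;y,t)-C\delta^{0.32}-o(1).$$
The same argument applies at the starting point. Hence $\mathcal M_N$ is tight and its limits are continuous.

Condition (L1) follows from (8.5), and (L2) is inherited from the lattice. Condition (L3) follows from Lemma 8.4 with $R$ ranging over the powers of two.

**Step 3: locality.** Apply Lemma 8.1 with $n=\lfloor\varepsilon N\rfloor$ to strips of rescaled half-width $\varepsilon^{0.6}/4$. Then $L$ is of order $\varepsilon^{-1/15}$, and $Ln^{1/3}$ is of order $\varepsilon^{4/15}N^{1/3}$. Polynomially many such strips, in $1/\varepsilon$, suffice for every pair of endpoints in (L4) to lie in the middle half of one of them.

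With probability $1-O(\varepsilon^q)$, uniformly in large $N$, all the events $E_L$ hold and $\mathcal M_N\ge-2\varepsilon^{0.3}$ on all these pairs. Since $4/15<0.3$, (8.2) shows that confining each passage time to its strip changes it by at most $\kappa^{-1}\log2$.

The strips used for the two parts in (L4) are separated, so the two families of confined passage times are independent. Test against bounded Lipschitz functions and let $N\to\infty$ to obtain (L4).

**Step 4: solutions.** Use (8.1) with $\mu=\lambda_0\pm a'N^{-1/3}$, where $a'$ is large, together with Lemma 8.2. For every $a$, it follows that the supremum of $\mathcal M_N(x,0;y,t)+a|x|$, over all $x$ and over $(y,t)$ in a compact set, is tight. The assumptions on $f_N$ then confine both sides of (2.1) to bounded $x$. Hence $[h_N]_N(y,t)$ converges to $(f\mathcal M_{0,t})(y)$.

**Step 5: Brownian invariance.** Assume (i). Take $h_N=B^{\lambda_N}$, where $\lambda_N=\lambda_0+2a\mathsf h/(\mathsf xN^{1/3})$. The growth condition on $f_N$ follows from (H2). Since $v\mathsf x=2\mathsf h^2$, the functions $f_N$ converge to $W_a$.

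By stationarity, the increments of $[h_N]_N(\cdot,t)$ have the same limit. So Step 4 shows that $W_a\mathcal M_{0,t}$ has the increments of $W_a$. Taylor expansion of $\gamma$ gives $\mathbb E[h_N]_N(0,t)\to a^2t$, and Lemma 8.2 with (H2) gives uniform integrability. This proves (L5). ∎

**Proof of Theorem 4.1.** If (i) holds, Proposition 8.5 and Theorem 3.1 identify every subsequential limit as $\mathcal L$. This proves (ii) and the statement about solutions.

Conversely, assume (ii), and take $\lambda_N$ as in Step 5. By (H2), the functions $[B^{\lambda_N}]_N(\cdot,0)$ are tight, and every limit is continuous with asymptotic slope $2a$. By Step 4, the law of its increments is invariant under $\mathcal L$. Theorem A.4 identifies the limit as $W_a$, which is statement (i). ∎

**Proof of Corollary 4.2.** The corner growth model satisfies (M1)–(M3). The properties required in Section 2.2 are contained in [13, Theorem A.1]. The slope is $\lambda=g'(\xi)$ and the growth rate is $g(\xi)-\xi g'(\xi)$. Hence $c(\lambda)=\xi$ and $\gamma''=-1/g''>0$, which gives (H1).

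The first bound in (H2) is assumed. The second follows from the recursion for $B^\lambda$. The third follows by considering any fixed path. So Theorem 4.1 applies.

The Busemann functions of different slopes are jointly stationary. Therefore every joint limit is jointly invariant under $\mathcal L$, and Theorem A.4 identifies it. ∎

## 9. Interacting diffusions: proofs

We prove Theorem 5.1 by checking the hypotheses of Theorem 4.1. The noise $\omega_{n,i}$ consists of the increments of $W_i$ on $[n-1,n]$.

### 9.1. The flow

Start with real initial data on $\{i\ge a\}$, and set $h_{a-1}\equiv-\infty$. Equation (5.1) is then a triangular system of ordinary differential equations for $h_i-W_i$. Each right side is nonnegative, nondecreasing in $h_{i-1}$ and nonincreasing in $h_i$. So there is a unique global solution, and the comparison principle holds.

Let $h^1,\dots,h^m$ be solutions and put $H=\bigoplus_jh^j$. The inequality $F''\ge\kappa F'$ says that $s\mapsto F(\kappa^{-1}\log s)$ is convex. Apply Jensen's inequality with the weights $p_j=e^{\kappa(h_i^j-H_i)}$:
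$$\frac d{dt}(H_i-W_i)=\sum_jp_jF(h^j_{i-1}-h^j_i)\ge F(H_{i-1}-H_i).$$
Thus $H$ is a supersolution.

It follows that $e^{\kappa h_y(1)}$ is a monotone, homogeneous and subadditive function of $(e^{\kappa h_i(0)})_{a\le i\le y}$. Such a function is Lipschitz, so it extends continuously to data that take the value $-\infty$. These extensions are consistent in $a$ because $F(-\infty)=0$.

For arbitrary data, take the increasing limit over truncations. The resulting maps $\Theta_n$ are continuous along increasing sequences and satisfy (M1)–(M3).

To bound the passage times from below, fix $j\ge0$ and start from $\delta_0$. Let $O$ be the largest oscillation of $W_0,\dots,W_j$ on $[0,1]$. By (5.2), $F'\ge\kappa F$, and so $\int^\infty du/F(u)<\infty$.

Consequently, if $h_{i-1}\ge-b$ on $[s,1]$, then $h_i\ge-b-2O-C_j$ on $[s+1/(j+1),1]$, whatever the value of $h_i(s)$. By induction, $G(0,0;1,j)\ge-C_j(1+O)$. The reverse triangle inequality now gives the last bound in (H2).

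### 9.2. Busemann functions

The stationary solutions are known [10, 17, 22]. We include the Burke argument for completeness.

Let $h_a(t)=\theta t+\widetilde W(t)$, where $\widetilde W$ is a two-sided standard Brownian motion independent of $(W_i)_{i>a}$. The gap $u=h_a-h_{a+1}$ must solve
$$du=(\theta-F(u))\,dt+d(\widetilde W-W_{a+1}).$$
This diffusion is reversible, with invariant density $e^{\theta u-V(u)-\psi(\theta)}$. Its drift is strictly decreasing, so two stationary solutions driven by the same noise coincide. The stationary solution is therefore a function of the past increments of $\widetilde W-W_{a+1}$. In particular it is independent of $\Sigma=\widetilde W+W_{a+1}$.

We have
$$2\,dh_a=d\Sigma+(\theta+F(u))\,dt+du,\qquad2\,dh_{a+1}=d\Sigma+(\theta+F(u))\,dt-du.$$
The reversal $(\Sigma(t),u(t))\mapsto(-\Sigma(-t),u(-t))$ preserves the law. It turns the increments of $h_{a+1}(t)$ into those of $-h_a(-t)$. Hence $h_{a+1}$ is a Brownian motion with drift $\theta$, and its increments before time $0$ are independent of $u(0)$.

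Iterate this construction, and let $a\to-\infty$ using Kolmogorov's extension theorem. We obtain a solution of (5.1) on $\mathbb Z\times\mathbb R$ with stationary increments. At each time, its gaps $u_i=h_{i-1}-h_i$ are i.i.d. and independent of the later noise.

It remains to check that this solution evolves by the maps $\Theta_n$. Let $h^{(a)}$ be the solution whose data agree with $h(0)$ on $\{i\ge a\}$ and equal $-\infty$ elsewhere. Put $D_i=h_i-h_i^{(a)}\ge0$. Then $D_a'=F(u_a)$, and convexity of $F$ gives $D_i'\le F'(u_i)D_{i-1}$ for $i>a$. Iterating and applying the Cauchy–Schwarz inequality,
$$D_i(1)\le\frac1{\sqrt{(i-a)!}}\int_0^1F(u_a)\,dt\prod_{j=a+1}^i\Bigl(\int_0^1F'(u_j)^2\,dt\Bigr)^{1/2}.$$
By (5.2), $F(u_j)$ and $F'(u_j)$ have finite second moments. By the ergodic theorem, the random factors grow at most exponentially in $i-a$. So $D_i(1)\to0$ as $a\to-\infty$, as required.

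We have constructed a Busemann function of slope $\lambda=-\psi'(\theta)$ and growth rate $\theta$. Its time increments are Gaussian. Its spatial increments are i.i.d. with variance $\psi''(\theta)$, and have exponential moments locally uniformly in $\theta$. Rosenthal's inequality gives the first bound in (H2). Donsker's theorem for triangular arrays gives statement (i), with $v=\psi''(\theta)$.

### 9.3. Curvature

Differentiating the identity $\gamma(-\psi'(\theta))=\theta$ gives
$$c=1/\psi'',\qquad\gamma''=-\psi'''/(\psi'')^3.$$
Let $\bar u=u-\psi'(\theta)$ be a centered gap. Integration by parts gives
$$\operatorname{Cov}(F(u),\bar u)=1,\qquad\operatorname{Cov}(F(u),\bar u^2)=0.$$
The polynomial $P=\bar u^2-(\psi'''/\psi'')\bar u-\psi''$ is orthogonal to all affine functions of $u$. By the last display, $\mathbb E[F(u)P]=-\psi'''/\psi''$.

Subtract from $F$ its chord through the two roots of $P$. Since $F$ is strictly convex, the difference has the same sign as $P$ everywhere. Hence $\mathbb E[F(u)P]>0$, and so $\psi'''<0$. This proves (H1).

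Theorem 4.1 now gives convergence to $\mathcal L$, with $\mathsf h^3=|\psi'''|/(2\psi'')$. The last statement of Theorem 5.1 is the convergence of $\mathcal M_N(0,0;0,1)$. ∎

## Appendix A. The directed landscape: previously known results

**Theorem A.1** [7]. *The directed landscape is a random continuous function on $\mathbb R^4_\uparrow$. It satisfies* (L1), (L2), *and the bound in* (L3) *with an almost surely finite constant. The kernels $\mathcal L_{0,t}(x,y)$ and $\mathcal L_{0,t}(y,x)$ have the same law. The variable $\mathcal L(0,0;0,1)$ has the GUE Tracy–Widom law.*

The next formula is due to [18]. The form with hitting kernels is also given in [24], and the identification with the landscape is in [21].

**Theorem A.2.** *Let $f$ be a profile supported in $[-A,A]$. Let $P_f(z,z')$ be the transition density, from time $-A$ to time $A$, of a Brownian motion of variance $2$, restricted to the paths that hit $f$. Put*
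$$S_{\tau,x}(z,z')=\frac1{2\pi i}\int_\Gamma e^{\tau\alpha^3/3+x\alpha^2+(z-z')\alpha}\,d\alpha .$$
*For $x_1<\dots<x_m$,*
$$\mathbb P\bigl\{(\mathcal L_{0,\tau}f)(x_i)\le r_i\text{ for all }i\bigr\}=\det(I+Q-T).$$
*The Fredholm determinant is taken on the direct sum of the spaces $L^2(r_i,\infty)$, and*
$$Q_{ij}=\mathbf 1\{i<j\}\,e^{(x_j-x_i)\partial^2},\qquad T_{ij}=(S_{\tau,-x_i-A})^*\,P_f\,S_{\tau,x_j-A}.$$

**Theorem A.3** [9]. *Let $\mathcal M$ be a random continuous function on $\mathbb R^4_\uparrow$ that satisfies the reverse triangle inequality and has independent increments. Suppose $\langle b,\mathcal M_{s,t}f\rangle$ has the law of $\langle b,\mathcal L_{s,t}f\rangle$ for all $s<t$ and all finitely supported $b$ and $f$. Then $\mathcal M$ has the law of $\mathcal L$.*

**Theorem A.4** [4]. *Let $a_1<\dots<a_k$. Consider laws of $k$-tuples of continuous functions that vanish at $0$ and have asymptotic slopes $2a_1,\dots,2a_k$. Exactly one such law is invariant under the simultaneous maps $b\mapsto b\mathcal L_{0,t}-(b\mathcal L_{0,t})(0)$. It is the corresponding marginal of the stationary horizon. For $k=1$ it is the law of $W_{a_1}$.*

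## Appendix B. An auxiliary lemma

**Lemma B.1.** *Let $h:[0,T]\to[-\infty,\infty)$ be upper semicontinuous. For a Brownian motion $X$ started at $z$, put*
$$L_\alpha(z)=E_z\bigl[e^{\alpha X(T)};\ X\ge h\text{ on }[0,T]\bigr].$$
*If $\alpha>\alpha'$, $z<z'$ and $L_0(z)>0$, then*
$$1\le\frac{L_\alpha(z')/L_{\alpha'}(z')}{L_\alpha(z)/L_{\alpha'}(z)}\le e^{(\alpha-\alpha')(z'-z)}.$$

*Proof.* The constraint is a decreasing limit of constraints at finitely many times. We may therefore assume that it involves only finitely many times, among them $T$.

Let $p_{z,h}$ be the joint density of $X$ at the positive times among these, tilted by $e^{\alpha'X(T)}$ and conditioned on the constraint. Then $L_\alpha(z)/L_{\alpha'}(z)$ is the mean of $e^{(\alpha-\alpha')X(T)}$ under $p_{z,h}$.

The heat kernel is log-supermodular. So for $z\le z'$ and $h\le h'$,
$$p_{z',h'}(\mathbf x\vee\mathbf y)\,p_{z,h}(\mathbf x\wedge\mathbf y)\ge p_{z',h'}(\mathbf x)\,p_{z,h}(\mathbf y).$$
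By Preston's theorem [23], this inequality implies that $p_{z',h'}$ stochastically dominates $p_{z,h}$.

Put $s=z'-z$. The densities $p_{z,h}$, $p_{z',h}$ and $p_{z',h+s}$ are then stochastically increasing in this order. The third is the translate of the first by $s$. Both inequalities follow. ∎
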